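\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\bR{\mathbf R}\def\bC{\mathbf C}\def\cO{\mathcal O}
\def\Sym{\operatorname{Sym}}\def\td{\operatorname{td}}\def\tr{\operatorname{tr}}
\def\Ric{\operatorname{Ric}}\def\ch{\mathrm{ch}}\def\q{\mathfrak q}
\def\KKK{\mathrm{K3}}\def\Kum{\mathrm{Kum}}\def\OG{\mathrm{OG}}
\def\RR{\mathrm{RR}}\def\SH{\mathrm{SH}}
\def\sigmabar{{\overline\sigma}}
\def\inner#1{\langle #1\rangle}

\title[Sharp Riemann--Roch bounds for the second Betti number]{Sharp Riemann--Roch bounds for the second Betti number of hyperkähler manifolds}
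\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Beckmann--Song and Sawon gave a conditional bound for the second Betti number of a hyperkähler manifold in terms of its Riemann--Roch polynomial. On the two infinite series of examples, it misses the true value by an amount linear in the dimension. We prove a stronger inequality, with correction terms coming from $H^{2,1}$ and $H^{3,1}$, which is an equality for every known deformation type. In dimension $2n\ge6$ the method also gives $b_3\le 3n+19$, and a logarithmic bound for $b_2$ when $b_3\ne0$. Finally, we show that the Verbitsky component can contain all Chern classes only in dimension at most ten. These results are also valid for irreducible symplectic orbifolds.
\end{abstract}
\maketitle

\section{Introduction}
The Betti numbers and the characteristic classes of a compact hyperkähler manifold constrain each other strongly. Guan \cite{Guan} used this to bound the second Betti number in dimension four. One of his inequalities was extended to all dimensions by Beckmann--Song \cite{BS} and by Sawon \cite{Sawon}, and our aim is to make that extension sharp.

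Let $X$ be an irreducible compact hyperkähler manifold of dimension $2n\ge4$, with Betti numbers $b_i$ and Beauville--Bogomolov--Fujiki form $q_X$. The \emph{Verbitsky component} $\SH(X)$ is the subalgebra of $H^*(X,\bR)$ generated by $H^2(X,\bR)$. A characteristic class $a\in H^{4k}(X,\bR)$ has a \emph{generalized Fujiki constant} $C(a)$, defined by $\int_Xa\beta^{2n-2k}=C(a)q_X(\beta)^{n-k}$ for $\beta\in H^2(X,\bR)$. Write the Riemann--Roch polynomial as
\[
\RR_X(q)=\sum_{i=0}^n\frac{C(\td_{2n-2i})}{(2i)!}q^i=A_0q^n+A_1q^{n-1}+A_2q^{n-2}+\cdots,
\]
and put
\[
\kappa\coloneqq1-\frac{2nA_0A_2}{(n-1)A_1^2},\qquad s\coloneqq\frac1\kappa,\qquad B_X\coloneqq s-2n+2.
\]
According to \cite[Theorem~1.1]{BS}, if $\kappa>0$, then
\begin{equation}\label{eq:BS}
b_2\le B_X,
\end{equation}
with equality exactly when $c_2\in\SH(X)$. The condition $\kappa>0$ will come out of our computations (Corollary~\ref{cor:kappa}), so $s$ and $B_X$ are always defined.

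The bound \eqref{eq:BS} is attained by five known deformation types, namely $\KKK^{[2]}$, $\KKK^{[3]}$, $\Kum_2$, $\OG_6$ and $\OG_{10}$. Along the infinite series it gets steadily worse. It gives $n+17+\frac{12}{n+1}$ instead of $23$ for $\KKK^{[n]}$, and $n+5$ instead of $7$ for $\Kum_n$.

Our main result accounts exactly for both discrepancies. If $n\ge3$ and $b_3\neq0$, set
\[
\varepsilon_2\coloneqq\frac{6(n-2)^2\,b_3}{(3n-2)b_3+8(3n-5)-2(b_2-2)(b_2-3)}.
\]
If $n\ge4$ and $h^{3,1}>h^{1,1}$, set
\[
\varepsilon_3\coloneqq\frac{(5n+7)(n-2)(n-3)^2}{8n^3+9n^2-62n-3-(n-1)^2(n-2)\tau},\qquad
\tau\coloneqq\frac{9(n+3)+(2n+7)s}{(n+3)(2n+1)-s}.
\]
In the remaining cases let $\varepsilon_2$, respectively $\varepsilon_3$, be zero.

\begin{theorem}\label{thm:main}
Let $X$ be a hyperkähler manifold of dimension $2n\ge4$.
\begin{enumerate}
\item The denominators above are positive whenever they occur, and
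\begin{equation}\label{eq:main}
b_2\le B_X-\max(\varepsilon_2,\varepsilon_3).
\end{equation}
\item Equality holds in \eqref{eq:main} for the types $\KKK^{[n]}$ and $\Kum_n$ for all $n\ge2$, and for $\OG_6$ and $\OG_{10}$.
\item If $c_2\in\SH(X)$, then for $0\le r<n$ the Hodge number $h^{1,r}$ is $0$ for even $r$ and $b_2-2$ for odd $r$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:known}
If $X$ has the Riemann--Roch polynomial of $\Kum_n$ and $b_3\ne0$, then $b_2\le7$. If $X$ has the Riemann--Roch polynomial of $\KKK^{[n]}$ and $h^{3,1}>h^{1,1}$, then $b_2\le23$.
\end{corollary}

When $b_3\ne0$, we can also eliminate the Riemann--Roch polynomial from the estimates.

\begin{theorem}\label{thm:b3}
A hyperkähler manifold of dimension $2n\ge6$ satisfies $b_3\le3n+19$. If $b_3\neq0$, then
\[
b_2\le2\log_2(3n+19)+2.
\]
\end{theorem}

On the five types attaining \eqref{eq:BS}, all Chern classes lie in the Verbitsky component, see \cite[Corollary~2.9 and Section~4]{BS}. We show that this cannot happen beyond the dimension of $\OG_{10}$.

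\begin{theorem}\label{thm:SH}
Let $X$ be a hyperkähler manifold of dimension $2n\ge6$.
\begin{enumerate}
\item If $c_2,c_4,c_6\in\SH(X)$, then $2n\le10$.
\item If all Chern classes lie in $\SH(X)$, then
\[
(2n,b_2)\in\{(6,5),\ (6,8),\ (6,23),\ (10,24)\}.
\]
In the last three cases $X$ has the Chern numbers of $\OG_6$, $\KKK^{[3]}$ and $\OG_{10}$, respectively.
\end{enumerate}
\end{theorem}

The idea behind Theorem~\ref{thm:main} is to add classes $y\in H^{r,1}(X)$ as new vertices to Rozansky--Witten graphs. An integral of $y^4$ is then a sum over graphs with four vertices. The conjugate class $\overline y\in H^{1,r}(X)$ is a vertex with a single leg, so the conjugate integral is elementary. Comparing the two gives exact relations between graphs, which we combine with the Hodge--Riemann relations for tensor bundles.

These tools are set up in Section~\ref{sec:tensors} and applied in Section~\ref{sec:inequality}. Theorem~\ref{thm:SH} is proved in Section~\ref{sec:SH}. Section~\ref{sec:orbifolds} treats orbifolds, and Section~\ref{sec:further} lists what remains open.

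\subsection*{Relation to other work}
The SYZ theorem \cite{EM} has recently led to absolute bounds for smooth $X$. Fu, Wang and Zheng obtain $b_2\le8n+13$ for $n\ge5$ \cite{FWZa}, and $b_2\le23$ for $n\ge10$ \cite{FWZb}. The bound $b_2\le23$ for sixfolds is proved in \cite{FWWZ}. For manifolds with $n\ge10$, the second half of Corollary~\ref{cor:known} is therefore already known. These bounds do not give \eqref{eq:main}, which restricts the Riemann--Roch polynomial even when $b_2$ is small. We use no Lagrangian fibration, so the cases $b_2=3,4$ and orbifolds are included. Conditional bounds for $b_2$ in the presence of odd cohomology were found by Kim--Laza \cite{KL}.

The tensor formalism is due to Kapranov \cite{Kapranov}, see also \cite{RW}. The Hodge theory of the bundles involved is due to Verbitsky \cite{Verbitsky}. The comparison of two Weyl tensors in Section~\ref{sec:cubic} is modelled on the classical identity between the alternating and the symmetric cubic tensors of $\mathfrak{sl}_N$ \cite{MSW}.

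\section{Tensor calculus}\label{sec:tensors}
Fix a hyperkähler metric on $X$ with symplectic form $\sigma$. Throughout, we put
\[
t\coloneqq h^{1,1}=b_2-2,\qquad s_0\coloneqq2n+t,\qquad n^{\underline k}\coloneqq n(n-1)\cdots(n-k+1).
\]

\subsection{Contractions}
We regard $V\coloneqq\Omega_X$ as a super vector bundle of odd parity. The form dual to $\sigma$ is then symmetric, the symmetric powers of $V$ are the bundles $\Omega_X^p$, and $V$ has superdimension $-2n$. A \emph{tensor} of degree $j$ with $m$ indices is an element of $H^j(X,V^{\otimes m})$ with $j\equiv m\pmod2$. With the Koszul sign rule, cup products, permutations and contractions of tensors follow the usual index calculus of an orthogonal space of dimension
\[
D=-2n.
\]
The words symmetric, alternating and trace refer to this calculus, and repeated indices are contracted. The metric is $\delta$, so $\tr\delta=-2n$. We write $\inner{A,A'}$ for the full contraction and $|A|^2\coloneqq\inner{A,A}$. This pairing is bilinear, and $|A|^2$ may be negative.

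A complete contraction lies in $H^{2k}(X,\cO_X)=\bC\sigmabar^k$. For $k\le n$ we treat it as a number by setting $\sigmabar=1$. Other factors of $\sigmabar$ are suppressed too. For instance, $\delta$ means $\sigmabar\delta$ in a formula of degree two.

The Atiyah class is an alternating tensor $f_{ijk}$ of degree one \cite{Kapranov}. The Atiyah class is natural for morphisms $\cO_X\to V^{\otimes m}[j]$ and vanishes for $\cO_X$. Hence every cohomology class $v$ of $V^{\otimes m}$ satisfies
\begin{equation}\label{eq:inv}
f_{i_1kl}\,v_{ki_2\dots i_m}+\dots+f_{i_mkl}\,v_{i_1\dots i_{m-1}k}=0.
\end{equation}
For $v=f$ this is the Jacobi identity. The symmetric tensor $K_{ij}\coloneqq f_{ikl}f_{jkl}$ is a non-zero multiple of $c_2$.

\subsection{Positivity}
The bundles $\Omega^{1,0}$ and $\Omega^{0,1}$ have parallel antilinear endomorphisms $J$, with $J^2=-1$, which fix $\sigma$ and $\sigmabar$. The Hermitian form $\inner{v,Jv}$ on $V$ is definite. We also allow indices in a constant odd symplectic vector space $H$ with such a map $J$, for which $\inner{v,Jv}$ has the same sign as on $V$.

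By the Lichnerowicz formula, the Dolbeault Laplacian with values in a tensor bundle is, up to a factor, $\nabla^*\nabla+\sum S_a\otimes S_a'$. Here $S_a\in\mathfrak{sp}(n)$ acts on $\Omega^{0,*}$ and $S'_a\in\mathfrak{sp}(n)$ acts on the coefficients. So the Laplacian commutes with $J$, with contractions, and with multiplication by $\sigmabar$ and its adjoint, compare \cite{Verbitsky}. Thus $J$ acts on cohomology through harmonic forms, and $J[a]=[Ja]$ whenever $a$ and $Ja$ are both closed. In particular, this action respects cup products.

We call a tensor \emph{real} if it is fixed by $J$. A tensor of degree two is \emph{primitive} if it is orthogonal to $\sigmabar h$ for every holomorphic tensor $h$. Holomorphic tensors are $\mathrm{Sp}(n)$-invariant, so they are built from $\delta$ and constants in $H$. Therefore a tensor is primitive if all its traces over indices in $V$ vanish.

\begin{lemma}\label{lem:HR}
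\begin{enumerate}
\item For $0\ne v\in H^1(X,V^{\otimes m})$, the number $\inner{v,Jv}$ is real and non-zero, and its sign depends only on $m$.
\item Let $A\neq0$ be a real primitive tensor of degree two with $m$ indices in $V\oplus H$. Then $|A|^2>0$ if $m=2$, and $|A|^2<0$ if $m=4$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $\Omega^{0,1}$, and on the $\sigmabar$-primitive part of $\Omega^{0,2}$, the Hermitian form $a\wedge Ja\wedge\sigmabar^{n-j}/\sigmabar^n$ is definite, where $j$ is the degree of $a$. The form $\inner{v,Jv}$ on $(V\oplus H)^{\otimes m}$ is definite as well. Integrating their tensor product on a harmonic representative proves (1).

In (2), the harmonic representative of $A$ is $A'+\sigmabar h$, with $A'$ pointwise primitive and $h$ holomorphic. Pairing with $\sigmabar Jh$ shows that $h=0$. As before, $|A|^2$ is then non-zero, with a sign depending only on $m$.

To find the signs, note that $J^2=1$ on $H^1(X,V)$. By (1) there is an orthonormal basis $\alpha_1,\dots,\alpha_t$ of this space on which $J$ acts by a common sign. The tensor
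\[
P\coloneqq\sum_k\alpha_k\otimes\alpha_k
\]
is real, and $P^2=P$ and $\tr P=t$. Its traceless part $P_0$ has $|P_0|^2=t+t^2/2n>0$, while $|P_0\otimes\delta|^2=-2n|P_0|^2<0$.
\end{proof}

We keep the notation $\alpha_k$ and $P$. The class $f$ is represented by the curvature, which is a real quartic form on the tangent bundle \cite{HS}. Hence $Jf$ is proportional to $f$. By Lemma~\ref{lem:HR}~(1) we may rescale $f$ so that $\tr K=|f|^2=1$. Then $Jf=\pm f$, and $f\otimes f$ is real. By \eqref{eq:inv} we have $K\alpha_k=0$, so $\inner{K,P}=0$.

Let $R,R'$ be real tensors of degree two with the symmetries of a Riemannian curvature tensor. Put $(\Ric R)_{jl}\coloneqq R_{ijil}$, and assume that both Ricci tensors have trace one. Define
\[
G(R,R')\coloneqq-(n+1)\inner{R,R'}-2\inner{\Ric R,\Ric R'}-\frac1{2n+1}.
\]

\begin{lemma}\label{lem:Weyl}
We have $G(R,R)\ge0$ and $G(R,R')^2\le G(R,R)\,G(R',R')$.
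\end{lemma}
\begin{proof}
The Weyl parts $W,W'$ are real and traceless. The standard formula
\[
\inner{W,W'}=\inner{R,R'}-\frac4{D-2}\inner{\Ric R,\Ric R'}+\frac2{(D-1)(D-2)}
\]
gives $G(R,R')=-(n+1)\inner{W,W'}$. Now apply Lemma~\ref{lem:HR}~(2).
\end{proof}

\subsection{Hodge symmetry}
We write the image of a tensor $a$ in $H^j(X,\Omega_X^m)$ as a polynomial $a_{i_1\dots i_m}z_{i_1}\cdots z_{i_m}$. We scale the form on $V$ by a real constant so that $\sigma=-\frac12z_iz_i$. For $a\in H^{2k,2l}(X)$ with $l\le n$, let $E(a)$ be the sum of its $(2k-1)!!$ complete contractions. So $E$ is the Gaussian average, computed by Wick's rule. If also $k\le n$, put
\[
I(a)\coloneqq\int_Xa\,\sigma^{n-k}\sigmabar^{n-l}\Big/\int_X(\sigma\sigmabar)^n.
\]
Then
\begin{equation}\label{eq:EI}
E(a)=n^{\underline k}\,I(a),\qquad I(\overline a)=\overline{I(a)},
\end{equation}
where the bar is ordinary complex conjugation on $H^*(X,\bC)$. The second identity is clear. For the first, a fibre of $\Omega^{2k}_X$ has only one invariant linear form up to scale, and $E(\sigma^k)=(-\frac12)^kD(D+2)\cdots(D+2k-2)=n^{\underline k}$.

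\begin{corollary}\label{cor:kappa}
We have $|K|^2=-\kappa$. The tensor $R^f_{ijkl}\coloneqq f_{ijm}f_{klm}$ satisfies
\begin{equation}\label{eq:Gff}
G(R^f,R^f)=(n+3)\kappa-\frac1{2n+1}.
\end{equation}
In particular, $\kappa>0$ and $s\le(n+3)(2n+1)$.
\end{corollary}
\begin{proof}
Wick's rule, \eqref{eq:EI} and the Fujiki relations for $\sigma+\sigmabar$ give
\[
1+2|K|^2=\frac{E(c_2^2)}{E(c_2)^2}=\frac{n-1}n\cdot\frac{I(c_2^2)}{I(c_2)^2}=\frac{(2n-3)C(1)C(c_2^2)}{(2n-1)C(c_2)^2}.
\]
By \cite[Corollary~2.7]{BS}, we have $C(1)=(2n)!A_0$, $C(c_2)=12(2n-2)!A_1$ and
\[
C(c_2^2)=144(2n-4)!\Bigl(4A_2-\frac{(n-1)A_1^2}{nA_0}\Bigr).
\]
Hence $1+2|K|^2=1-2\kappa$. By the Jacobi identity, $R^f$ is a curvature tensor. It has $\Ric R^f=K$ and $|R^f|^2=|K|^2$, which gives \eqref{eq:Gff}. The last assertion follows from Lemma~\ref{lem:Weyl}.
\end{proof}

The next result is the key step. Let $r\in\{2,3\}$, and let $y=y_{i_1\dots i_r}z_{i_1}\cdots z_{i_r}$ be a class in $H^{r,1}(X)$ given by a symmetric traceless tensor. For $r=2$ we give $y$ odd coefficients in a Grassmann algebra, so that it is even. Put $Y_{ij}\coloneqq y_{ik_2\dots k_r}y_{jk_2\dots k_r}$ and
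\[
\mu_r\coloneqq\frac{r-1}{2r(n-1)}.
\]

\begin{proposition}\label{prop:symmetry}
Assume $n>r$. Let $M=K$, or $M=\alpha\otimes\alpha$ with $\alpha\in H^{1,1}(X)$. Then
\begin{align}
\inner{M,Y}&=-\mu_r\tr M\,\tr Y,\label{eq:two}\\
E(y^4)&=\frac{3n}{n-1}\cdot\frac{n^{\underline{2r}}}{(n^{\underline r})^2}\,E(y^2)^2.\label{eq:four}
\end{align}
\end{proposition}
\begin{proof}
The class $x\coloneqq\overline y\in H^{1,r}(X)$ has a single index, and $Kx=0$ by \eqref{eq:inv}. We claim that $\inner{\alpha,x}=0$ for all $\alpha\in H^{1,1}(X)$. For $r=2$ this holds because $H^3(X,\cO_X)=0$. For $r=3$ we have $E(\overline\alpha y)=0$ since $y$ is traceless, and we apply \eqref{eq:EI}.

Let $m=M_{ij}z_iz_j$. Its conjugate is a multiple of $c_2$ or the square of a class in $H^{1,1}(X)$. So every contraction between $\overline m$ and $x$ vanishes, and $E(\overline mx^2)=E(\overline m)E(x^2)$. By \eqref{eq:EI}, this reads $I(\overline mx^2)=\frac n{n-1}I(\overline m)I(x^2)$. Conjugating and using \eqref{eq:EI} again, we get
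\[
E(my^2)=\frac{n-r}{n-1}E(m)E(y^2).
\]
On the other hand, Wick's rule gives $E(y^2)=r!\tr Y$ and
\[
E(my^2)=r!\bigl(\tr M\tr Y+2r\inner{M,Y}\bigr).
\]
This proves \eqref{eq:two}.

If $n<2r$, then $y^4=0$ for reasons of type, and both sides of \eqref{eq:four} vanish. Otherwise we start from $E(x^4)=3E(x^2)^2$, that is, from $I(x^4)=\frac{3n}{n-1}I(x^2)^2$. The conjugate of this identity is \eqref{eq:four}.
\end{proof}

\section{The inequality}\label{sec:inequality}
We prove Theorems~\ref{thm:main} and~\ref{thm:b3} in this section. The quantity to be bounded from below is
\[
g\coloneqq B_X-b_2=s-s_0.
\]
Put $e\coloneqq\delta-P$. Then $|e|^2=-s_0$, $\inner{e,P}=0$ and $\inner{e,K}=1$. The tensor $K_0\coloneqq K+e/s_0$ is real and orthogonal to $e$ and $P$, hence traceless. Moreover
\begin{equation}\label{eq:K0}
|K_0|^2=\frac1{s_0}-\frac1s=\frac g{ss_0}.
\end{equation}
So Lemma~\ref{lem:HR} recovers \eqref{eq:BS}, and shows that $K=-e/s$ when equality holds. A second tensor improves the estimate as follows.

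\begin{proposition}\label{prop:index}
Let $\mu\ne\frac1{2n}$ be a real number. Let $Y$ be a real symmetric tensor of degree two with two indices such that
\[
\tr Y=1,\qquad\inner{K,Y}=-\mu,\qquad\inner{P,Y}=-t\mu.
\]
Then $g>0$, and $\nu\coloneqq-|Y|^2$ satisfies
\[
\nu\le2\mu(1-n\mu)-\frac{(1-2n\mu)^2}g.
\]
\end{proposition}
\begin{proof}
The tensor $Y_0\coloneqq Y+\mu P+\frac{1+t\mu}{s_0}e$ is real and orthogonal to $e$ and $P$. Using $1+t\mu=(1-2n\mu)+s_0\mu$, we find
\[
\inner{K_0,Y_0}=\frac{1-2n\mu}{s_0},\qquad|Y_0|^2=-\nu+2\mu(1-n\mu)+\frac{(1-2n\mu)^2}{s_0}.
\]
The first number is non-zero, so $K_0\ne0$ and $g>0$. By Lemma~\ref{lem:HR}, the Cauchy--Schwarz inequality and \eqref{eq:K0},
\[
|Y_0|^2\ge\frac{(1-2n\mu)^2s}{s_0g}=(1-2n\mu)^2\Bigl(\frac1{s_0}+\frac1g\Bigr).\qedhere
\]
\end{proof}

It remains to construct such tensors and to bound $\nu$ from below.

\subsection{Classes of type $(3,1)$}\label{sec:cubic}
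Assume $n\ge4$ and $h^{3,1}>h^{1,1}$, and put $\mu=\mu_3=\frac1{3(n-1)}$. The traceless tensors form a $J$-stable complement to $\sigma H^{1,1}(X)$ in $H^{3,1}(X)$, and $J^2=1$ on it. So there is a symmetric traceless tensor $d_{ijk}$ of degree one with $|d|^2=1$ and $Jd=\pm d$. By \eqref{eq:two}, Proposition~\ref{prop:index} applies to $Y_{ij}=d_{ikl}d_{jkl}$. It gives $g>0$ and
\begin{equation}\label{eq:up3}
9(n-1)^2\nu\le4n-6-\frac{(n-3)^2}g.
\end{equation}

Let $T\coloneqq d_{ilm}d_{jkm}d_{ikp}d_{jlp}$ be the tetrahedral contraction. For $y=d_{ijk}z_iz_jz_k$, Wick's rule gives $E(y^2)=6$ and $E(y^4)=108-1944\nu+1296T$. By \eqref{eq:four},
\[
1-18\nu+12T=\frac{(n-3)(n-4)(n-5)}{(n-1)^2(n-2)}.
\]
Equivalently,
\begin{equation}\label{eq:T3}
3\nu-2T=\lambda_3\coloneqq\frac{4n^2-21n+29}{3(n-1)^2(n-2)}.
\end{equation}

Consider the real curvature tensor $R^d_{ijkl}\coloneqq d_{ilm}d_{jkm}-d_{ikm}d_{jlm}$. Its Ricci tensor is $Y$, and $|R^d|^2=-2\nu-2T=\lambda_3-5\nu$ by \eqref{eq:T3}. For $v=d$, the identity \eqref{eq:inv} reads
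\[
f_{ijm}d_{jkp}+f_{klm}d_{ilp}+f_{plm}d_{ikl}=0.
\]
Pair it with its first term. The first product is $\inner{K,Y}=-\mu$, and the other two are equal by symmetry in $k$ and $p$. Hence
\[
\inner{R^f,R^d}=2f_{ijm}f_{klm}d_{ilp}d_{jkp}=\mu.
\]
It follows that
\[
G(R^f,R^d)=-\frac13-\frac1{2n+1},\qquad G(R^d,R^d)=(5n+7)\nu-(n+1)\lambda_3-\frac1{2n+1}.
\]
The first number is non-zero. So Lemma~\ref{lem:Weyl} and \eqref{eq:Gff} show that $s<(n+3)(2n+1)$, and that
\begin{equation}\label{eq:low3}
(5n+7)\nu-(n+1)\lambda_3\ge\frac1{2n+1}\Bigl(1+\frac{4(n+2)^2s}{9\bigl((n+3)(2n+1)-s\bigr)}\Bigr)=\frac\tau9.
\end{equation}
We multiply \eqref{eq:low3} by $9(n-1)^2(n-2)$ and insert \eqref{eq:up3}. Since
\[
(5n+7)(4n-6)(n-2)-3(n+1)(4n^2-21n+29)=8n^3+9n^2-62n-3,
\]
the result is
\begin{equation}\label{eq:final3}
0<\frac{(5n+7)(n-2)(n-3)^2}g\le8n^3+9n^2-62n-3-(n-1)^2(n-2)\tau.
\end{equation}

\subsection{Classes of type $(2,1)$}\label{sec:odd}
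Assume $n\ge3$ and $p\coloneqq h^{2,1}=b_3/2>0$, and put $\mu=\mu_2=\frac1{4(n-1)}$. All classes in $H^{2,1}(X)$ are traceless, because $H^1(X,\cO_X)=0$. By Lemma~\ref{lem:HR}~(1), contraction is a symplectic form on $H^{2,1}(X)$ for which $\inner{v,Jv}$ is definite.

We take for $H$ the dual space, changing the sign of its form if necessary. Its indices are $a,b$, and its superdimension is $-p$. The tautological element of $H^{2,1}(X)\otimes H$ is a tensor $\xi_{ija}$ of degree one, which we view as a family of symmetric matrices $\xi_a$. Rescale it so that $|\xi|^2=1$. Then $J\xi=\pm\xi$ and
\[
\tr(\xi_a\xi_b)=-\frac1p\delta_{ab}.
\]
We apply Proposition~\ref{prop:symmetry} to $y=\xi_{ija}z_iz_j\eta_a$, where the $\eta_a$ generate the Grassmann algebra of $H$. Contracting the two indices in $H$ in \eqref{eq:two}, we see that Proposition~\ref{prop:index} applies to the matrix $Y=\xi_a\xi_a$. Thus $g>0$ and
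\begin{equation}\label{eq:up2}
\nu\le\mu^2\Bigl(6n-8-\frac{4(n-2)^2}g\Bigr).
\end{equation}

Write $\xi_\eta=\xi_a\eta_a$. Wick's rule gives $E(y^2)=2\tr\xi_\eta^2$ and $E(y^4)=12(\tr\xi_\eta^2)^2+48\tr\xi_\eta^4$. So \eqref{eq:four} becomes
\[
\tr\xi_\eta^4=-\lambda_2(\tr\xi_\eta^2)^2,\qquad\lambda_2\coloneqq\frac{3n-5}{4(n-1)^2}=4(3n-5)\mu^2.
\]
Put $T\coloneqq\tr(\xi_a\xi_b\xi_a\xi_b)$. Summing the three complete contractions of the indices in $H$, we obtain
\begin{equation}\label{eq:T2}
2\nu-T=\lambda_2\Bigl(1-\frac2p\Bigr).
\end{equation}

The next lemma uses the Clifford module structure of $H^{2,1}(X)$, which is familiar from the work of Looijenga--Lunts \cite{LL} and Verbitsky. We need it with its normalization.

\begin{lemma}\label{lem:Clifford}
We have $b_3\ge2^{t/2}$ and $\nu+T\ge2t(t-1)\mu^2/p$.
\end{lemma}
\begin{proof}
Let $\gamma_k\colon H^{2,1}(X)\to H^{1,2}(X)$ be contraction with $\alpha_k$. Polarizing \eqref{eq:two} in $\alpha$ and $y$ gives
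\[
\inner{\gamma_ky,\gamma_ly'}+\inner{\gamma_ly,\gamma_ky'}=-2\mu\,\delta_{kl}\inner{y,y'}.
\]
Both spaces have dimension $p$, so each $\gamma_k$ is invertible and each $\gamma_k^{-1}\gamma_l$ is an isometry. The operators $\gamma_1^{-1}\gamma_k$, for $2\le k\le t$, anticommute and have square $-1$. Hence $p\ge2^{\lfloor(t-1)/2\rfloor}$, which gives the first claim.

Consider the real tensor $Z_{ijab}\coloneqq[\xi_a,\xi_b]_{ij}$. It has $|Z|^2=-2(\nu+T)$. Let $Z^{kl}\in H^{\otimes2}$ be its contraction with $\alpha_k\otimes\alpha_l$, and put $Z'\coloneqq\sum_{k,l}\alpha_k\otimes\alpha_l\otimes Z^{kl}$. Then $\inner{Z,Z'}=|Z'|^2=\sum_{k,l}|Z^{kl}|^2$. The difference $Z-Z'$ is real and alternating in $i,j$, hence primitive. By Lemma~\ref{lem:HR},
\[
-2(\nu+T)\le\sum_{k,l}|Z^{kl}|^2.
\]
Here $Z^{kk}=0$. For $k\ne l$ we have $Z^{kl}_{ab}=2\inner{\xi_a\alpha_k,\xi_b\alpha_l}$, which is $2\mu/p$ times an isometry of $H$. So $|Z^{kl}|^2=(2\mu/p)^2(-p)=-4\mu^2/p$, and the second claim follows.
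\end{proof}

Adding \eqref{eq:T2} to the second inequality of the lemma gives
\[
3\nu\ge\mu^2\Bigl(4(3n-5)\Bigl(1-\frac2p\Bigr)+\frac{2t(t-1)}p\Bigr).
\]
Together with \eqref{eq:up2}, this yields
\begin{equation}\label{eq:final2}
0<\frac{6(n-2)^2}g\le3n-2+\frac{4(3n-5)-t(t-1)}p.
\end{equation}

\subsection{Proofs of the bounds}
We first evaluate the corrections on the two series. The Hodge numbers are taken from \cite{GS}, and the values of $B_X$ from \cite[Examples~2.10 and~2.11]{BS}.

\begin{example}[$\KKK^{[n]}$-type, $n\ge4$]\label{ex:K3}
Here $h^{3,1}=22$, $h^{1,1}=21$ and $s=3(n+3)^2/(n+1)$. Hence $\tau=3(n+6)/(n-2)$, and the denominator of $\varepsilon_3$ is
\[
5n^3-3n^2-29n-21=(5n+7)(n-3)(n+1).
\]
Therefore
\[
B_X-\varepsilon_3=n+17+\frac{12}{n+1}-\frac{(n-2)(n-3)}{n+1}=23.
\]
\end{example}

\begin{example}[$\Kum_n$-type, $n\ge3$]\label{ex:Kum}
Here $b_2=7$ and $b_3=8$. The denominator of $\varepsilon_2$ is $48(n-2)$, so $B_X-\varepsilon_2=(n+5)-(n-2)=7$.
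\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from \eqref{eq:BS}, \eqref{eq:final3} and \eqref{eq:final2}. The five known types not covered by Examples~\ref{ex:K3} and~\ref{ex:Kum} already attain \eqref{eq:BS}. This proves (2).

If $c_2\in\SH(X)$, then $g=0$ and $K=-e/s$. Let $x\in H^{1,r}(X)$. The equation $Kx=0$ says
\[
\sigmabar x=\sum_k\alpha_k\inner{\alpha_k,x},\qquad\inner{\alpha_k,x}\in H^{r+1}(X,\cO_X).
\]
For $r<n$, multiplication by $\sigmabar$ is injective on $H^{1,r}(X)$, as one sees on harmonic forms. So $x=0$ for even $r$, and $x\in\sigmabar^{(r-1)/2}H^{1,1}(X)$ for odd $r$. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:known}]
For the polynomial of $\KKK^{[n]}$, use \eqref{eq:BS} if $n\le3$. If $n\ge4$, the number $\varepsilon_3$ depends only on $n$ and $s$, so the computation of Example~\ref{ex:K3} applies.

For the polynomial of $\Kum_n$ we have $b_2=n+5-g$. This settles $n=2$, and also $n=3$ because $g>0$. Let $n\ge4$ and suppose $b_2\ge8$. Then $t\ge6$, and $p\ge4$ by Lemma~\ref{lem:Clifford}. The right-hand side of \eqref{eq:final2} is therefore at most $3n-2+(12n-40)/4=6(n-2)$. Hence $g\ge n-2$, a contradiction.
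\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:b3}]
We may assume $b_3\ne0$, and we keep the notation of Section~\ref{sec:odd}. The real curvature tensor
\[
R^\xi_{ijkl}\coloneqq\xi_{ila}\xi_{jka}-\xi_{ika}\xi_{jla}
\]
has Ricci tensor $Y$ and $|R^\xi|^2=-2/p-2T$. By \eqref{eq:inv} we have $f_{ijm}\xi_{jka}=-f_{klm}\xi_{ila}$, so $\inner{R^f,R^\xi}=-2\inner{K,Y}=2\mu$. Using \eqref{eq:T2} to eliminate $T$, we find
\begin{align*}
G(R^\xi,R^\xi)&=\frac{16(n+1)^2(2n-3)\mu^2}p+(4n+6)\nu-2(n+1)\lambda_2-\frac1{2n+1},\\
G(R^f,R^\xi)&=-2n\mu-\frac1{2n+1}=-\frac{2(2n-1)(n+2)}{2n+1}\mu.
\end{align*}
We have $G(R^f,R^f)\le(n+3)/s$ and $(2n-1)^2(n+2)^2\ge(2n+1)^2(n+3)(n-1)$. So Lemma~\ref{lem:Weyl} gives $G(R^\xi,R^\xi)\ge4(n-1)s\mu^2$. Now insert \eqref{eq:up2}, together with $\frac1{2n+1}\ge(8n-20)\mu^2$ and $s\ge2n+1+g$. We get
\begin{align*}
\frac{16(n+1)^2(2n-3)}p&\ge8n^2-16n-16+4(n-1)g+\frac{8(2n+3)(n-2)^2}g\\
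&\ge8n^2-16n-16+16n(n-2).
\end{align*}
The last step uses the inequality of arithmetic and geometric means, and $(n-1)(2n+3)\ge2n^2$ for $n\ge3$. Thus
\[
b_3=2p\le\frac{4(n+1)^2(2n-3)}{3n^2-6n-2}\le3n+19.
\]
The second inequality here amounts to $n^3+35n^2-104n-26\ge0$, which holds for $n\ge3$. The bound for $b_2=t+2$ follows from Lemma~\ref{lem:Clifford}.
\end{proof}

\section{Characteristic classes in the Verbitsky component}\label{sec:SH}
In this section we assume $c_2\in\SH(X)$, so that $s=b_2+2n-2$ and $K=-e/s$. Consider the bundle $F\coloneqq T_X\oplus\cO_X^{\oplus t}$ of rank $s$, and put $\beta\coloneqq1-24/s$.

\begin{proposition}\label{prop:wheeling}
For $0\le k\le n$ we have $C\bigl((\td^{1/2}\ch F)_{2k}\bigr)=s\beta^kC(\td^{1/2}_{2k})$.
\end{proposition}
\begin{proof}
We use the strut $\ell$, the wheels $w_m$, the graph $\Theta$ and the wheeling element $\Omega$ as in \cite[Section~5.2]{BS}. The Rozansky--Witten weight system sends $\Omega$ to $\td^{1/2}$ and $w_m$ to $-m!\,\ch_m(T_X)$. Gluing $\ell^k$ to a graph with $2k$ legs gives the Fujiki constant of the corresponding class, up to a non-zero factor independent of the graph \cite[Section~5.3]{BS}.

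Let $\Upsilon$ be the operation that glues all legs of $\Omega$ to some legs of a graph, and then attaches the remaining legs symmetrically to a line. The Wheeling Theorem \cite{BLT} says that $\Upsilon$ takes disjoint union to concatenation. Hence $\Upsilon(\ell^k)=\Upsilon(\ell)^k$, where $\Upsilon(\ell)$ is a chord plus $\Theta/24$.

Label the line by $T_X$ and take the supertrace. The left-hand side becomes the gluing of $\ell^k$ to $\Omega\sum_mw_m/m!$, where $w_0=-2n$. On the right-hand side the chord acts as a multiple of $K$. Dividing by the same identity for the label $\cO_X$, we obtain
\[
\frac{C\bigl((\td^{1/2}\ch T_X)_{2k}\bigr)}{C(\td^{1/2}_{2k})}=-\tr(\delta+\lambda e)^k
\]
for a constant $\lambda$ independent of $k$. As $e^2=e$ and $\tr e=-s$, this equals $s(1+\lambda)^k-t$. For $k=1$ the left-hand side is $2n-24$, so $1+\lambda=\beta$.
\end{proof}

We recall two formulas. Let $\q\in\SH^4(X)$ be the dual of $q_X$. If $a$ is a polynomial of degree $4k<4n$ in $\q$ and the Chern classes, then \cite[Proposition~2.4]{BS} gives
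\begin{equation}\label{eq:q}
C(\q a)=\frac{s-2k}{2n-2k-1}C(a).
\end{equation}
By the theorem of Nieper-Wißkirchen \cite{NW}, see \cite[Theorem~2.5]{BS}, there is a constant $r_X>0$ with
\[
C(\td^{1/2}_{2k})=\frac{(2n-2k)!}{(2n)!}\binom nk(2r_X)^kC(1).
\]

Put $u\coloneqq-r_X\q/2$ and $c\coloneqq-s/2$, and write $(c)_k=c(c+1)\cdots(c+k-1)$. Note that $c+n-1=-b_2/2<0$. To a characteristic class $a$ we attach the polynomial
\[
\widehat a\coloneqq\sum_{k=0}^n\frac{C(a_{2k})}{C(u^k)}u^k.
\]
The map $a\mapsto\widehat a$ is $\bR[u]$-linear by \eqref{eq:q}. The difference $a-\widehat a$ is orthogonal to $\SH(X)$, on which the intersection form is non-degenerate. So $a=\widehat a$ whenever $a\in\SH(X)$. The two formulas and Proposition~\ref{prop:wheeling} give, modulo $u^{n+1}$,
\begin{equation}\label{eq:Bessel}
\widehat{\td^{1/2}}=\Phi(u),\qquad\widehat{\td^{1/2}\ch F}=s\,\Phi(\beta u),\qquad\text{where }\Phi(u)\coloneqq\sum_k\frac{u^k}{k!\,(c)_k}.
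\end{equation}

We will see that these identities are incompatible with multiplicativity in degree six. Let $L$ and $Q$ be the coefficients of $u^6$ in $\log\Phi(u)$ and in $s\Phi(\beta u)/\Phi(u)$. As $s=-2c$ and $\beta=1+12/c$, both are rational functions of $c$.

\begin{lemma}\label{lem:modular}
With $\Pi\coloneqq c^6(c+1)^3(c+2)^2(c+3)(c+4)(c+5)$, we have
\[
65520L-691Q=-\frac{1152\,(c-124)(2c-1)(2c-3)}{5\,\Pi}.
\]
\end{lemma}
\begin{proof}
Modular forms shorten the computation. It suffices to treat the case where $c$ is a positive multiple of $12$. Let $\phi=\eta^{2c}=q^{c/12}(1-2cq+\cdots)$, where $\eta$ is the Dedekind function, and let
\[
\Psi\coloneqq\frac1\phi\sum_k\frac{(q\frac d{dq})^k\phi}{k!\,(c)_k}\Bigl(\frac{12u}c\Bigr)^k=\Phi(u)+sq\bigl(\Phi(\beta u)-\Phi(u)\bigr)+O(q^2).
\]
The coefficient of $u^6$ in $\log\Psi$ is $L+Qq+O(q^2)$. The Serre derivative of $\phi$ is zero, so the formula for Cohen--Kuznetsov series \cite[Section~5.2]{Zagier} reads
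\[
\Psi=e^{E_2u/c}\sum_kh_k\Bigl(\frac uc\Bigr)^k,\qquad h_k=\frac{g_k}{k!\,(c)_k}.
\]
Here $g_0=1$, $g_1=0$ and $g_{k+1}=\partial g_k-k(k+c-1)E_4g_{k-1}$. The $E_{2k}$ are the Eisenstein series, and $\partial$ is the derivation with $\partial E_4=-4E_6$ and $\partial E_6=-6E_4^2$. The recursion gives
\begin{gather*}
g_2=-cE_4,\qquad g_3=4cE_6,\qquad g_4=3c(c-6)E_4^2,\qquad g_5=-8c(5c-12)E_4E_6,\\
g_6=32c(5c-12)E_6^2-3c(5c^2-90c+72)E_4^3.
\end{gather*}
So the coefficient of $u^6$ in $\log\Psi$ is $c^{-6}(h_6-h_2h_4-\frac12h_3^2+\frac13h_2^3)=xE_4^3+yE_6^2$, with
\[
x=-\frac{(c+2)(67c^2+244c+192)}{15\,\Pi},\qquad y=-\frac{2(c+1)(19c^2+87c+108)}{15\,\Pi}.
\]
Hence $L=x+y$ and $Q=720x-1008y$. We conclude that
\[
65520L-691Q=1728(441y-250x)=-\frac{1152\,(4c^3-504c^2+995c-372)}{5\,\Pi},
\]
and the cubic factors as stated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SH}]
(1) Suppose $n\ge6$. By assumption, $\ch_2$, $\ch_4$ and $\ch_6$ lie in $\bR[u]$. A monomial in the classes $\ch_{2k}$ of cohomological degree at most $24$ has at most one factor with $k\ge4$. Hence $a\mapsto\widehat a$ is a ring homomorphism on characteristic classes, modulo $u^7$. In terms of Bernoulli numbers,
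\[
\log\td^{1/2}=-\sum_{k\ge1}\frac{B_{2k}}{4k}\ch_{2k},\qquad-\frac{B_{12}}{24}=\frac{691}{65520}.
\]
By \eqref{eq:Bessel}, we get $\widehat{\ch_{12}}=Qu^6$ and $65520L=691Q$. This contradicts Lemma~\ref{lem:modular}, because $c<-5$.

(2) By (1) we have $n\in\{3,4,5\}$. Now $\td^{1/2}=\Phi(u)$, which expresses every Chern class through $u$ and $c$. In particular $c_2=24u/c$. By Vandermonde's identity, the coefficient of $u^n$ in $\Phi(u)^2$ is $(2c+n-1)_n/(n!\,(c)_n^2)$. So $\chi(X,\cO_X)=n+1$ determines $\int_Xu^n$, and all Chern numbers depend only on $n$ and $b_2$. This gives the last assertion, as well as
\[
\int_Xc_2^n=(n+1)!\Bigl(\frac{12}s\Bigr)^n\prod_{i=0}^{n-1}\frac{(b_2+2i)^2}{b_2+i}.
\]
For $n=3,4,5$, this integer is $(n+1)!\,12^n$ times
\[
\frac{(s-4)(s-2)}{s(s-3)},\qquad\frac{(s-6)(s-4)(s-2)^2}{s^2(s-3)(s-5)},\qquad\frac{(s-8)(s-6)(s-4)(s-2)^2}{s^3(s-5)(s-7)},
\]
respectively. In each case integrality forces $s=2^i3^j$. By Corollary~\ref{cor:kappa} we also have $2n+1\le s\le(n+3)(2n+1)$.
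\begin{itemize}
\item For $n=3$, the number $s-3$ has no prime factor larger than $3$. This leaves $s\in\{9,12,27\}$, that is, $b_2\in\{5,8,23\}$.
\item For $n=5$, the number $s-5$ has no prime factor larger than $5$. This leaves $s=32$, that is, $b_2=24$.
\item For $n=4$, neither $s-3$ nor $s-5$ has a prime factor larger than $5$. This leaves $s=9$ and $\beta=-5/3$. The coefficient of $u^4$ in $\Phi(u)\Phi(zu)$ is then proportional to $\psi(z)=21+28z+30z^2+28z^3+21z^4$. By \eqref{eq:Bessel},
\[
\chi(X,F)=9\cdot5\cdot\frac{\psi(-5/3)}{\psi(1)}=\frac{95}3,
\]
which is not an integer.\qedhere
\end{itemize}
\end{proof}

\begin{remark}
The function in Lemma~\ref{lem:modular} vanishes when $2c=-s$ equals $1$, $3$ or $248$. The last two values are the dimensions of $\mathfrak{sl}_2$ and $\mathfrak e_8$. These are the members of Deligne's exceptional series \cite{Deligne} whose invariants of degree at most six are all powers of the Killing form. The computation was suggested by this analogy, in which $F$ plays the role of a simple Lie algebra of dimension $-s$.
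\end{remark}

\section{Orbifolds}\label{sec:orbifolds}
An \emph{irreducible symplectic orbifold} is a compact Kähler orbifold with singular locus of codimension at least four, whose smooth locus is simply connected and has its holomorphic $2$-forms spanned by a symplectic form. Its Chern classes and Riemann--Roch polynomial are understood in the orbifold sense of \cite[Section~3]{BS}.

\begin{theorem}
Theorem~\ref{thm:main}~(1) and~(3), Corollary~\ref{cor:known}, Theorem~\ref{thm:b3} and Theorem~\ref{thm:SH}~(1) hold for irreducible symplectic orbifolds.
\end{theorem}
\begin{proof}
Such an orbifold has a Kähler metric with holonomy $\mathrm{Sp}(n)$ by Campana \cite{Campana}. Harmonic theory and the Bochner principle are valid for orbifold bundles. The identity \eqref{eq:inv} holds because its left-hand side is, up to a constant, $\overline\partial\nabla^{1,0}v$ for a closed representative $v$. This gives the tensor calculus, Lemma~\ref{lem:HR}, \eqref{eq:EI} and the Rozansky--Witten weight system.

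The form $q_X$, the local Torelli theorem and the generalized Fujiki constants are provided by Menet \cite{Menet}. As in the smooth case, local Torelli implies that the $(n+1)$-st power of an isotropic class vanishes, so the intersection form on $\SH(X)$ is non-degenerate. The results of \cite{BS} used above extend to orbifolds by \cite[Theorem~3.2]{BS} and its proof. Our arguments use nothing else, except for the integrality of Chern numbers and of $\chi(X,F)$ and the equality $\int_X\td=n+1$. These enter only in Theorem~\ref{thm:SH}~(2).
\end{proof}

\section{Further discussions}\label{sec:further}
The strongest statement one could hope for is that $c_2\in\SH(X)$ holds only for the five known deformation types, so that \eqref{eq:BS} is strict for every other manifold. We do not prove this. By Theorems~\ref{thm:main}~(3) and~\ref{thm:SH}, a counterexample of dimension at least $12$ would have the smallest possible $h^{1,r}$ for all $r<n$, and one of $c_4$, $c_6$ would lie outside $\SH(X)$. In dimension six, $c_2\in\SH(X)$ forces all Chern classes into $\SH(X)$ by \cite[Corollary~2.9]{BS}. So a sixfold attaining \eqref{eq:BS} has $b_2\in\{5,8,23\}$, and we have not excluded the value $5$.

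The second assertion of \cite[Proposition~2.8]{BS}, taken with $k=n-1$, would pass from $c_2$ to all Chern classes in every dimension. The argument given there uses the injectivity of multiplication by $\sigmabar$ on $H^{2k-2,2k-2}(X)$, which is available only for $2k\le n+1$. We have therefore not relied on it.

Finally, our estimates involve the Riemann--Roch polynomial only through $s$, which does not change when $q_X$ is rescaled. They do not decide the value of $C(\ch_4)$ predicted in \cite[Conjecture~1.2]{BS}.

\end{document}
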